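\documentclass[10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\H}{\mathsf{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
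\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Crit}{\mathsf{Crit}}
\newcommand{\Max}{\mathsf{Max}}
\newcommand{\dist}{\mathsf{dist}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hamilton--Jacobi equations with order-preserving gradients]{Non-convex Hamilton--Jacobi equations with order-preserving gradients on convex cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hamilton--Jacobi equation, convex cone, variational formula, selection principle, quantum inference}
\subjclass[2020]{35F21, 35D40, 82B44, 81P45}

\begin{abstract}
We consider a Hamilton--Jacobi equation on a convex cone whose nonlinearity and initial condition have order-preserving gradients. Neither function is assumed to be convex. We prove that the viscosity solution is the largest action among the characteristics, and that every almost-everywhere solution with an order-preserving gradient is the viscosity solution. The formula and the selection principle extend to infinite dimensions. As an application, we identify the limit conditional entropy in sparse inference from arbitrary non-commuting quantum observations.
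\end{abstract}

\maketitle

\section{Introduction}

In \cite{M,CXtensor,CMX,DM1}, the free energies of mean-field inference models are studied through the equation
\begin{align}\label{e.hj}
\begin{cases}
\partial_t f-\H(\nabla f)=0,\quad&\text{on $\R_+\times\C$},\\
f(0,\cdot)=\psi,&\text{on $\C$},
\end{cases}
\end{align}
where $\R_+=[0,\infty)$ and $\C$ is a convex cone. Chen and Xia \cite{CX} proved that no boundary condition is needed when $\H$ and $\psi$ are monotone. They also adapted to cones the two classical representations of the solution: the Hopf--Lax formula for convex $\H$, and the Hopf formula for convex $\psi$.

When $\H$ is not convex, the applications use convexity of the free energy twice. It provides the Hopf formula, and it identifies the limit, for instance through the convex selection principle of \cite{CMX}. The recent solutions of non-convex spin glass models \cite{CIM,BCHIM} also rest on a convex initial condition. In sparse inference, convexity can fail \cite{KM}. For a model of this kind, Dominguez and Mourrat \cite{DM2} showed that the limit, if it exists, is the action of some characteristic, without determining which one. General theory cannot settle this. Indeed, Roos \cite{Roos} showed that if $\H$ is neither convex nor concave, then the viscosity solution need not be the action of any characteristic.

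In this paper, we obtain a third representation and a matching selection principle, with no convexity assumption on either $\H$ or $\psi$. We assume instead that $\nabla\H$ and $\nabla\psi$ preserve the orders given by two cones. The cones need not define lattices. In inference, this assumption follows from the data processing inequality. It therefore holds even for quantum observations, where there is no posterior distribution, and we use it to solve a general sparse model of that type.

The main difficulty is to show that the optimal characteristic depends monotonically on the spatial variable. The lattice argument of Topkis \cite{Topkis} is not available. We couple infinitely many copies of the characteristic equation along a line, construct two monotone fronts, and slide one past the other. The coupled system and its energy come from threshold saturation in coding theory \cite{YJNP,KYMP,KRU}, and the last step is in the spirit of the sliding method \cite{BN}.

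\subsection{Definitions and the main results}

\subsubsection{Characteristics}
In all settings below, $\nabla\psi$ takes values in a compact convex set $\cP$. The characteristics through $(t,x)$ are indexed by
\begin{align*}
\Crit(t,x)=\big\{p\in\cP:\ p=\nabla\psi(x+t\nabla\H(p))\big\},
\end{align*}
and the action of $p$ is
\begin{align*}
J_{t,x}(p)=\psi(x+t\nabla\H(p))-t\la p,\nabla\H(p)\ra+t\H(p).
\end{align*}
Throughout, $f$ denotes the function
\begin{align}\label{e.f}
f(t,x)=\max_{p\in\Crit(t,x)}J_{t,x}(p),
\end{align}
and $\Max(t,x)$ is the set of maximizers. We call $(t,x)$ \textit{regular} if $\Max(t,x)$ has one element, which we then denote by $p(t,x)$. Formulas of the form \eqref{e.f} have appeared for particular models with convex $\psi$; see \cite{Miolane}.

\subsubsection{Finite-dimensional cones}
Let $\cH$ be a finite-dimensional Hilbert space, and let $\C\subset\cH$ be a pointed closed convex cone with nonempty interior $\mathring\C$. Let $\cD$ be any closed convex cone contained in the dual cone $\C^*$, and let $\cP\subset\cH$ be compact and convex. We assume the following:
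\begin{enumerate}[label={\rm(M)}]
\item\label{i.M} $\psi\in C^1(\C)$ and $\H\in C^1(\cH)$ satisfy $\nabla\psi(\C)\subset\cP$ and $\nabla\H(\cP)\subset\C$. Moreover, for $x,x'\in\C$ and $p,p'\in\cP$,
\begin{align*}
x'-x\in\C&\ \Longrightarrow\ \nabla\psi(x')-\nabla\psi(x)\in\cD,\\
p'-p\in\cD&\ \Longrightarrow\ \nabla\H(p')-\nabla\H(p)\in\C.
\end{align*}
\end{enumerate}
As in \cite{CX}, a continuous $u:\R_+\times\C\to\R$ is a \textit{viscosity solution} if $\partial_t\phi-\H(\nabla\phi)$ is nonpositive (resp., nonnegative) at every local maximum (resp., minimum) of $u-\phi$ in $(0,\infty)\times\mathring\C$, for every smooth $\phi$.

Let $\mathfrak L$ be the class of Lipschitz functions $u:\R_+\times\C\to\R$ with $\nabla u\in\cP$ almost everywhere. Let $\mathfrak L^\nearrow$ consist of those $u\in\mathfrak L$ such that, for each $v\in\C$, we have $\nabla u(t,x+v)-\nabla u(t,x)\in\cD$ for almost every $(t,x)$.

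\begin{theorem}\label{t.finite}
Under \ref{i.M}, the following holds:
\begin{enumerate}\setlength\itemsep{0.5em}
\item {\rm(Variational representation)} The function $f$ in \eqref{e.f} is the unique viscosity solution of \eqref{e.hj} in $\mathfrak L$.
\item {\rm(Monotonicity)} Almost every $(t,x)$ is regular and satisfies $\nabla f(t,x)=p(t,x)$. Moreover, $f\in\mathfrak L^\nearrow$.
\item {\rm(Selection principle)} If $u\in\mathfrak L^\nearrow$ satisfies $\partial_tu=\H(\nabla u)$ almost everywhere, then $u$ is a viscosity solution.
\item {\rm(Whole space)} Suppose that the conditions on $\psi$ hold on all of $\cH$. Then \eqref{e.f} is the Lipschitz viscosity solution on $\R_+\times\cH$, even without the condition $\nabla\H(\cP)\subset\C$.
\end{enumerate}
\end{theorem}

The proof is completed in Section~\ref{s.finite}. For special nonlinearities, uniqueness of weak solutions in a class similar to $\mathfrak L^\nearrow$ was obtained in \cite{CXtensor}, using a sign condition on the divergence of the characteristic field. Part (3) needs no such condition.

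\begin{example}
Let $\C=\cD$ be the cone of positive semi-definite matrices of size at least two, and let $\cP$ be its intersection with a large ball. The nonlinearities of \cite{CXtensor,CMX} are $\H(p)=\la A,p^{\otimes d}\ra$ with $A$ positive semi-definite; one of them is $p_{11}p_{22}$. On $\C$, their first and second derivatives along directions in $\C$ are nonnegative, so they satisfy \ref{i.M}. Take $\psi(x)=g(\tr x)+\eps\chi(x)$, where $g$ is smooth, $g'$ is positive and bounded, $g''>0$, and $\chi\neq0$ is any smooth function with compact support in $\mathring\C$. Then \ref{i.M} holds for small $\eps>0$, while $\psi$ is neither convex nor concave.
\end{example}

\subsubsection{Cones in normed spaces}
Let $E$ and $E'$ be real normed spaces with a bilinear pairing $\la p,x\ra$, for $p\in E'$ and $x\in E$. Our general assumptions are the following:
\begin{enumerate}[label={\rm(A\arabic*)}]
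\item\label{i.A1} $\cK\subset E$ and $\cK'\subset E'$ are closed convex cones, and the pairing is nonnegative on $\cK'\times\cK$. We write $x\le x'$ if $x'-x\in\cK$, and $p\le p'$ if $p'-p\in\cK'$.
\item\label{i.A2} $\cV\subset E$ and $\cP\subset E'$ are compact and convex. The set $\cV$ contains $0$ and an element $k$ such that $0\le v\le k$ for all $v\in\cV$. For some $L>0$,
\begin{align*}
\|p\|=\sup_{v\in\cV}|\la p,v\ra|\quad\forall p\in E',\qquad\quad|\la p,x\ra|\le L\|x\|\quad\forall p\in\cP,\ x\in E.
\end{align*}
The spatial domain is the cone $\C=\R_+\cV$.
\item\label{i.A3} $\psi:\C\to\R$ and $\H:\cP\to\R$ have continuous increasing gradients $\nabla\psi:\C\to\cP$ and $\nabla\H:\cP\to\kappa\cV$, for some $\kappa>0$.
\end{enumerate}
Here, \textit{increasing} means order-preserving. A \textit{gradient} is a map whose pairing with the direction of any segment in the domain gives the derivative along that segment.

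We say that $u:\R_+\times\C\to\R$ \textit{solves the equation at $(t,x)\in(0,\infty)\times\C$ with gradient $q\in\cP$} if
\begin{align}\label{e.pointwise}
\lim_{s\downarrow0}\frac{u(t+s\tau,x+sv)-u(t,x)}{s}=\tau\H(q)+\la q,v\ra,\quad\forall\tau\in\R,\ v\in\C.
\end{align}
By \ref{i.A2}, there is at most one such $q$.

\begin{definition}[Monotone and approximate solutions]\label{d.sol}\leavevmode
\begin{enumerate}
\item A Lipschitz function $u:\R_+\times\C\to\R$ is a \textit{monotone solution} if the following holds for all $(t,x)\in(0,\infty)\times\C$. The function $r\mapsto u(t,x+rk)$ is convex on $\R_+$. At each $r>0$ where it is differentiable, $u$ solves the equation at $(t,x+rk)$ with some gradient $q(r)$. The map $r\mapsto q(r)$ is increasing.
\item Functions $u_n:\R_+\times\C\to\R$ are \textit{approximate solutions} if $\partial_tu_n$ and $\nabla u_n$ exist and are continuous, $\partial_tu_n$ is bounded uniformly in $n$, each $\nabla u_n(t,\cdot)$ is an increasing map into $\cP$, and
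\begin{align}\label{e.approx}
\lim_{n\to\infty}\int_0^T\!\!\int_0^T\big|\partial_tu_n-\H(\nabla u_n)\big|(t,x+rk)\,\d r\,\d t=0
\end{align}
for all $T>0$ and all $x$ in a dense subset of $\C$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t.general}
Under \ref{i.A1}--\ref{i.A3}, the following holds:
\begin{enumerate}\setlength\itemsep{0.5em}
\item {\rm(Variational representation)} The function $f$ in \eqref{e.f} is the unique monotone solution with $f(0,\cdot)=\psi$.
\item {\rm(Monotonicity)} For every $(t,x)$, the point $(t,x+rk)$ is regular for all but countably many $r>0$. If $(t,x)$ and $(t,x')$ are regular and $x\le x'$, then $p(t,x)\le p(t,x')$.
\item {\rm(Selection principle)} If $u_n$ are approximate solutions and $u_n(0,\cdot)\to\psi$ pointwise, then $u_n\to f$ pointwise on $\R_+\times\C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Propositions~\ref{p.cp} and~\ref{p.exist} give Part (1), and Corollary~\ref{c.mono} gives Part (2). In Part (3), the functions $u_n$ are uniformly Lipschitz on a separable space. Hence every subsequence has a further subsequence that converges pointwise. The limit is a monotone solution by Proposition~\ref{p.select}, so it equals $f$.
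\end{proof}

\subsubsection{Sparse inference from quantum observations}
Let $\pi$ be a probability measure with full support on a finite set $\cA$. We also write $\pi$ for its products. A \textit{channel of arity $d$} is a family $Q=(Q_a)_{a\in\cA^d}$ of density matrices of some finite size. The arity is one unless stated otherwise. For channels $Q,R$ of the same arity, we set
\begin{align*}
\la Q,R\ra=\text{the mutual information of the bipartite state }\textstyle\sum_a\pi(a)\,Q_a\otimes R_a.
\end{align*}
We identify $Q$ with the bounded function $\la Q,\cdot\ra$. Let $\cQ_d$ be the closure of the set of channels of arity $d$ in the supremum norm, and let $\cQ=\cQ_1$. These sets are convex, since the direct sum $\lambda Q\oplus(1-\lambda)Q'$ represents $\lambda Q+(1-\lambda)Q'$. A constant channel represents $0$, and $k$ denotes the channel that reveals its input.

Fix a channel $W$ of arity $d$ and a channel $R_0$. Let $X=(X_1,\dots,X_N)$ be independent labels with law $\pi$. An \textit{observation of type $W$} consists of $d$ independent uniform indices $i_1,\dots,i_d$, together with a quantum system in the state $W_{(X_{i_1},\dots,X_{i_d})}$. Let $B_{N,t}$ consist of the $N$ \textit{side outputs} $(R_0)_{X_i}$ and of a Poisson number, with mean $tN$, of observations of type $W$. All of these are independent given $X$. We are interested in the conditional von Neumann entropy $\E\,S(X|B_{N,t})$, where $\E$ averages over the Poisson number.

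For channels $Q,R$, let $(Q\otimes R)_a=Q_a\otimes R_a$, and let $Q^{\boxtimes d}$ be the channel $a\mapsto Q_{a_1}\otimes\dots\otimes Q_{a_d}$ of arity $d$. Let $\Lambda_j(Q)$ send $a_j$ to the average of $W_a\otimes\bigotimes_{l\ne j}Q_{a_l}$ over $(a_l)_{l\neq j}$ with law $\pi$. We set
\begin{align}\label{e.H}
\Lambda(Q)=\frac1d\sum_{j=1}^d\Lambda_j(Q),\qquad\H(Q)=\la Q^{\boxtimes d},W\ra.
\end{align}
Section~\ref{s.channels} shows that $\cQ$ is compact and that $\la\cdot,\cdot\ra$, $\otimes$, $\Lambda$ and $\H$ extend continuously to it.

\begin{theorem}\label{t.quantum}
For all $\pi$, $W$, $R_0$ and $t\ge0$,
\begin{align*}
\lim_{N\to\infty}\frac1N\E\,S(X|B_{N,t})=\max_Q\Big\{\la k-Q,k\ra+td\,\la k-Q,\Lambda(Q)\ra-t\big(\H(k)-\H(Q)\big)\Big\},
\end{align*}
where the maximum is over the solutions $Q\in\cQ$ of
\begin{align}\label{e.DE}
Q=\sum_{n=0}^\infty e^{-td}\frac{(td)^n}{n!}\,R_0\otimes\Lambda(Q)^{\otimes n}.
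\end{align}
\end{theorem}

\begin{proof}
Lemmas~\ref{l.order} and~\ref{l.FN} and Proposition~\ref{p.compact} verify \ref{i.A1}--\ref{i.A3} with $\cV=\cP=\cQ$. By Proposition~\ref{p.approx} and Theorem~\ref{t.general}, the functions $F_N$ in \eqref{e.FN} converge to $f$. So the limit exists and equals $f(t,0)-t\H(k)$. By \eqref{e.psi} and $\nabla\H=d\Lambda$, the set $\Crit(t,0)$ is given by \eqref{e.DE}, and on this set $J_{t,0}(Q)-t\H(k)$ is the expression in braces.
\end{proof}

Equation \eqref{e.DE} is the density evolution of quantum messages, and the maximized quantity is the Bethe entropy. For commuting states, a Bethe formula was proved in \cite{CKPZ} under a convexity hypothesis on the interaction. Quantum message passing has been analyzed as a decoder for linear codes; see \cite{MPRP} and the references therein. Theorem~\ref{t.quantum} assumes no commutativity, convexity, symmetry, or linear structure.

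\subsection{Organization of the paper}
Section~\ref{s.prelim} gathers elementary consequences of the order. Section~\ref{s.mono} contains the coupling argument. In Section~\ref{s.wp}, we prove comparison, existence and selection, and deduce Theorem~\ref{t.finite}. Sections~\ref{s.channels} and~\ref{s.limit} treat the quantum model.

\subsubsection{Additional notation and convention}
We assume \ref{i.A1}--\ref{i.A3} in Sections~\ref{s.prelim}--\ref{s.wp}. Two elements are \textit{comparable} if one is below the other. We write $S$, $I$ and $D$ for the quantum entropy, mutual information and relative entropy, and use their standard properties freely \cite{OP}. The constant $C$ may change from line to line.

\section{Preliminary results}\label{s.prelim}

We first show that $\psi$ and $\H$ behave like convex functions on ordered sets of points. We then deduce that $f$ has supporting lines in the ordered directions.

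\begin{lemma}[Consequences of the order]\label{l.basic}\leavevmode
\begin{enumerate}
\item\label{i.norm} We have $\|p\|=\la p,k\ra$ for $p\in\cK'$. In particular, monotone sequences in $\cP$ converge.
\item\label{i.tangent} If $x,x'\in\C$ are comparable, then
\begin{align*}
\la\nabla\psi(x),x'-x\ra\le\psi(x')-\psi(x)\le\la\nabla\psi(x'),x'-x\ra.
\end{align*}
The same holds for $\H$, and for any function with an increasing gradient.
\item\label{i.jensen} If $q$ is an increasing map into $\cP$, defined on $[0,1]$ outside a countable set, then $\H(\int_0^1q)\le\int_0^1\H(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1). For $p\in\cK'$ and $v\in\cV$, we have $0\le\la p,v\ra\le\la p,k\ra$. Since $\la\cdot,k\ra$ is bounded on $\cP$, monotone sequences in this compact set are Cauchy.

Part (2). By \ref{i.A1}, the derivative along a segment with comparable endpoints is nondecreasing. So the function is convex on that segment.

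Part (3). If $q_1\le\dots\le q_n$, then the average of $q_1,\dots,q_{n-1}$ is below $q_n$. Convexity on ordered segments and induction give $\H(\frac1n\sum q_j)\le\frac1n\sum\H(q_j)$. Take $q_j$ to be a value of $q$ on $(\frac{j-1}n,\frac jn)$. By Part (1), the resulting step function is within $C/n$ of $q$ in $L^1$. We conclude by sending $n\to\infty$.
\end{proof}

\begin{lemma}[Supporting lines]\label{l.support}
The sets $\Crit(t,x)$ and $\Max(t,x)$ are nonempty and compact, and $f(0,\cdot)=\psi$. Let $p\in\Max(t,x)$. If $x'=x$, or if $t'=t$ and $x'$ is comparable with $x$, then
\begin{align}\label{e.support}
f(t',x')\ge f(t,x)+(t'-t)\H(p)+\la p,x'-x\ra.
\end{align}
Moreover, $f$ is Lipschitz and $\Max$ has a closed graph.
\end{lemma}

\begin{proof}
\textit{Step 1 (monotone iteration).} Set
\begin{align*}
\mathcal J_{t,x}(y,p)=\psi(y)+\la p,x-y\ra+t\H(p).
\end{align*}
Let $y_0\in\C$, and define $p_n=\nabla\psi(y_n)$ and $y_{n+1}=x+t\nabla\H(p_n)$. Suppose that $y_1$ is comparable with $y_0$. Then both sequences are monotone, so $p_n$ converges to some $p_\infty\in\Crit(t,x)$. Lemma~\ref{l.basic}\,\eqref{i.tangent}, applied to $\psi$ and then to $\H$, gives
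\begin{align*}
\mathcal J_{t,x}(y_n,p_n)\le\mathcal J_{t,x}(y_{n+1},p_n)\le\mathcal J_{t,x}(y_{n+1},p_{n+1}).
\end{align*}
Hence $J_{t,x}(p_\infty)\ge\mathcal J_{t,x}(y_0,p_0)$.

The choice $y_0=0$ shows that $\Crit(t,x)$ is nonempty. Compactness and the initial condition are clear. To get \eqref{e.support}, run the iteration at $(t',x')$ from $y_0=x+t\nabla\H(p)$. Then $p_0=p$, and $y_1-y_0$ lies in $\cK\cup(-\cK)$. The value $\mathcal J_{t',x'}(y_0,p)$ is the right-hand side of \eqref{e.support}.

\textit{Step 2 (Lipschitzness).} By \eqref{e.support}, $f(\cdot,x)$ is Lipschitz with coefficient $\max_\cP|\H|$. Fix any $x,x'\in\C$, and set $g(a,b)=f(t,ax+bx')$ on $\R_+^2$. Since $x,x'\in\cK$, the inequality \eqref{e.support} applies in each variable, so $g$ is Lipschitz. At an interior point of differentiability, it also gives $\partial_ag=\la p,x\ra$ and $\partial_bg=\la p,x'\ra$ for any $p\in\Max(t,ax+bx')$. Thus $|\partial_ag-\partial_bg|\le L\|x-x'\|$ almost everywhere, which yields $|g(1,0)-g(0,1)|\le L\|x-x'\|$. Finally, the graph of $\Max$ is closed because $f$, $J$, $\nabla\psi$ and $\nabla\H$ are continuous.
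\end{proof}

\section{Monotonicity}\label{s.mono}

We prove that maximizers at ordered points are ordered (Proposition~\ref{p.order}), and deduce that most points are regular (Corollary~\ref{c.mono}).

\begin{proposition}[Ordering of maximizers]\label{p.order}
Let $t\geq0$, and let $x,x'\in\C$ satisfy $x+\delta k\le x'$ for some $\delta>0$. Let $p$ minimize $\la\cdot,k\ra$ over $\Max(t,x)$, and let $p'$ maximize $\la\cdot,k\ra$ over $\Max(t,x')$. Then $p\le p'$.
\end{proposition}

\begin{proof}
Choose $\ell>0$ such that $\ell\cV$ contains $x+t\kappa\cV$ and $x'+t\kappa\cV$. Set $p_-=\nabla\psi(0)$ and $p_+=\nabla\psi(\ell k)$. On $\ell\cV$, we have $p_-\le\nabla\psi\le p_+$. In particular, $p$ and $p'$ lie between $p_-$ and $p_+$.

\textit{Step 1 (the coupled system).} Fix an integer $m\ge\ell/\delta$. For $\bp=(p_i)_{i\in\mathbb Z}\in\cP^{\mathbb Z}$, set
\begin{align*}
\hat p_i=\frac1m\sum_{j=0}^{m-1}p_{i-j},\quad y_i=x+t\nabla\H(\hat p_i),\quad\hat y_i=\frac1m\sum_{j=0}^{m-1}y_{i+j},\quad(\bT\bp)_i=\nabla\psi(\hat y_i).
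\end{align*}
Define $\bT'$ in the same way with $x'$ in place of $x$. Both maps preserve the componentwise order and commute with shifts. They also commute with the reflection $i\mapsto-i$, since $\hat y_i$ is an average over all intervals of $m$ integers that contain $i$. The constant sequences $p$ and $p'$ are fixed by $\bT$ and $\bT'$, respectively.

Since $\hat y_{i+1}-\hat y_i=\frac1m(y_{i+m}-y_i)$ and $0\le y_j\le\ell k$, we have
\begin{align}\label{e.slow}
-\tfrac\ell mk\le\hat y_{i+1}-\hat y_i\le\tfrac\ell mk.
\end{align}
Hence $\hat y_{i+1}\le\hat y_i+x'-x$, which gives
\begin{align}\label{e.slide}
(\bT\bp)_{i+1}\le(\bT'\bp)_i,\quad\forall i\in\mathbb Z.
\end{align}

\textit{Step 2 (a lower front).} We define sequences $\bp^n$ as follows. For $i\le0$, set $p_i^n=p_-$. For $i\ge1$, set $p_i^0=p$ and $p_i^{n+1}=(\bT\bp^n)_i$. Since $\bp^0$ is below the constant sequence $p$, we have $\bp^1\le\bp^0$. By induction, $p_i^n$ decreases in $n$, increases in $i$, and equals $p$ for $i>nm$.

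The limit $\ba=\lim_n\bp^n$ is increasing in $i$. It satisfies $a_i=p_-$ for $i\le0$ and $a_i=(\bT\ba)_i$ for $i\ge1$. In particular, $\ba\le\bT\ba$. Moreover, $a_\infty=\lim_{i\to\infty}a_i$ belongs to $\Crit(t,x)$ and satisfies $a_\infty\le p$.

\textit{Step 3 (energy).} We show that $a_\infty\to p$ as $m\to\infty$. Let $G(q)=\la q,x\ra+t\H(q)$, so that $y_i=\nabla G(\hat p_i)$. Define
\begin{align*}
\cE_i(\bp)=\psi(\hat y_i)+G(\hat p_{i-1})-\frac1m\sum_{j=i-m}^{i-1}\la p_j,y_{j+m}\ra.
\end{align*}
The identity
\begin{align*}
\tfrac1m\big(\la p_i,y_{i+m}\ra-\la p_{i-m},y_i\ra\big)=\la p_i,\hat y_{i+1}-\hat y_i\ra+\la\hat p_i-\hat p_{i-1},y_i\ra
\end{align*}
yields
\begin{align*}
\cE_{i+1}-\cE_i={}&\big[\psi(\hat y_{i+1})-\psi(\hat y_i)-\la p_i,\hat y_{i+1}-\hat y_i\ra\big]\\
&+\big[G(\hat p_i)-G(\hat p_{i-1})-\la\hat p_i-\hat p_{i-1},y_i\ra\big].
\end{align*}
Take $\bp=\bp^n$ and $i\ge0$. The sequences $\hat p_i$ and $\hat y_i$ are increasing, so Lemma~\ref{l.basic}\,\eqref{i.tangent} applies to both brackets. It shows that the second one is nonpositive. For the first one, we also use $\nabla\psi(\hat y_{i+1})=p^{n+1}_{i+1}\le p^n_{i+1}$ and \eqref{e.slow}. We obtain
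\begin{align}\label{e.energy}
\cE_{i+1}(\bp^n)-\cE_i(\bp^n)\le\la p^n_{i+1}-p^n_i,\hat y_{i+1}-\hat y_i\ra\le\tfrac\ell m\big|\la p^n_{i+1}-p^n_i,k\ra\big|.
\end{align}
The last expression telescopes, by monotonicity in $i$. For large $i$, we have $\cE_i(\bp^n)=J_{t,x}(p)=f(t,x)$. Therefore,
\begin{align*}
\cE_i(\bp^n)\ge f(t,x)-\tfrac\ell m\|p_+-p_-\|,\quad\forall i,n\ge0.
\end{align*}
Sending $n\to\infty$ and then $i\to\infty$ gives the same lower bound for $J_{t,x}(a_\infty)$. So every limit point $q$ of $a_\infty$ as $m\to\infty$ belongs to $\Max(t,x)$ and satisfies $q\le p$. By the choice of $p$, we get $\|p-q\|=\la p-q,k\ra\le0$, proving the claim.

\textit{Step 4 (an upper front).} Repeat Steps 2 and 3 with $(\bT',p',p_+)$ in place of $(\bT,p,p_-)$. Now $p_i^n$ increases in $n$ and decreases in $i$. Reversing both orders does not affect the signs of the pairings or Lemma~\ref{l.basic}\,\eqref{i.tangent}, so \eqref{e.energy} still holds. After reflecting the index, we obtain an increasing sequence $\bb$ with
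\begin{align*}
b_i=p_+\ \text{ for }i\ge0,\qquad b_i\ge p'\ \text{ for all }i,\qquad\bT'\bb\le\bb.
\end{align*}
Its limit $b_{-\infty}$ converges to $p'$ as $m\to\infty$, by the choice of $p'$.

\textit{Step 5 (sliding).} We have $a_i\le b_i$ for all $i$, because $a_i=p_-$ for $i\le0$ and $b_i=p_+$ for $i\ge0$. Suppose that $a_{i+n}\le b_i$ for all $i$. Then \eqref{e.slide} gives
\begin{align*}
a_{i+n+1}\le(\bT\ba)_{i+n+1}\le(\bT'\ba)_{i+n}\le(\bT'\bb)_i\le b_i.
\end{align*}
By induction, $a_\infty\le b_{-\infty}$. Sending $m\to\infty$, we conclude that $p\le p'$.
\end{proof}

\begin{corollary}\label{c.mono}
For each $(t,x)$, the function $g(r)=f(t,x+rk)$ is convex on $\R_+$. If $g$ is differentiable at $r>0$, then $(t,x+rk)$ is regular. If $(t,x)$ and $(t,x')$ are regular and $x\le x'$, then $p(t,x)\le p(t,x')$.
\end{corollary}

\begin{proof}
By \eqref{e.support}, each $p\in\Max(t,x+rk)$ gives a supporting line of $g$ at $r$ with slope $\la p,k\ra$. So $g$ is convex, and $\la\cdot,k\ra$ is constant on $\Max(t,x+rk)$ wherever $g$ is differentiable. Take points of differentiability $0<r_1<r<r_2$, with maximizers $p_1,p,p_2$. Proposition~\ref{p.order} gives $p_1\le p\le p_2$, so $\|p-p_1\|\le g'(r_2)-g'(r_1)$. Sending $r_1,r_2\to r$ shows that $p$ is unique.

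For the last claim, apply Proposition~\ref{p.order} to $x$ and $x'+\delta k$. Then send $\delta\to0$, using that $\Max$ has a closed graph.
\end{proof}

\section{Well-posedness}\label{s.wp}

We prove a comparison principle for monotone solutions, show that $f$ is such a solution, and show that limits of approximate solutions are as well. We then return to viscosity solutions in finite dimensions.

\subsection{Comparison principle}
For a monotone solution $w$ and $\eps>0$, set
\begin{align*}
w^\eps(t,x)=\frac1\eps\int_0^\eps w(t,x+rk)\,\d r.
\end{align*}
This function is $C^1$ along $k$, and $w^\eps\to w$ uniformly as $\eps\to0$. Fix $t>0$ and $x\in\C$, and let $q(r)$ be as in Definition~\ref{d.sol}. Let $\bar q$ and $\bar h$ be the averages of $q(r)$ and $\H(q(r))$ over $[0,\eps]$. Dominated convergence and Lemma~\ref{l.basic}\,\eqref{i.jensen} give, for $\tau\in\R$ and $v\in\C$,
\begin{align}\label{e.mollified}
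\lim_{s\downarrow0}\frac{w^\eps(t+s\tau,x+sv)-w^\eps(t,x)}s=\tau\bar h+\la\bar q,v\ra,\qquad\bar h\ge\H(\bar q).
\end{align}

\begin{proposition}[Comparison principle]\label{p.cp}
Any two monotone solutions $u,w$ satisfy $\sup_{\R_+\times\C}(u-w)=\sup_{\{0\}\times\C}(u-w)$.
\end{proposition}

\begin{proof}
Fix $t_0,\eps,\eta>0$ and $x_0\in\C$. Choose $\ell$ with $x_0\in\ell\cV$. The set
\begin{align*}
\Omega=\big\{(t,x):\ 0\le t\le t_0,\ x\in(\ell+\kappa(t_0-t))\cV\big\}
\end{align*}
is compact. Hence
\begin{align*}
\Psi(t,x,r)=(u-w^\eps)(t,x+rk)-\eta t-\frac\eta{r(1-r)}
\end{align*}
attains its maximum over $\Omega\times(0,1)$ at some $(t,x,r)$.

Suppose that $t>0$. The convex function $r'\mapsto u(t,x+r'k)$ is touched from above at $r$ by a $C^1$ function, so it is differentiable there. Thus $u$ solves the equation at $(t,x+rk)$ with some gradient $q$. Let $\bar q,\bar h$ be given by \eqref{e.mollified} at the same point, and set
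\begin{align*}
v=\int_0^1\nabla\H(\bar q+s(q-\bar q))\,\d s\in\kappa\cV.
\end{align*}
Then $\H(q)-\H(\bar q)=\la q-\bar q,v\ra$, and $(t-s,x+sv)\in\Omega$ for $s\in[0,t]$. The right derivative of $\Psi(t-s,x+sv,r)$ at $s=0$ is
\begin{align*}
-\H(q)+\bar h+\la q-\bar q,v\ra+\eta=\bar h-\H(\bar q)+\eta>0.
\end{align*}
This contradicts maximality, so $t=0$. Therefore $\Psi(t_0,x_0,r')\le\sup_{\{0\}\times\C}(u-w^\eps)$ for all $r'\in(0,1)$. We send $\eta$, $r'$ and $\eps$ to zero, in this order.
\end{proof}

\subsection{Existence and selection}

\begin{proposition}[Existence of solutions]\label{p.exist}
The function $f$ is a monotone solution. It solves the equation with gradient $p(t,x)$ at every regular $(t,x)$ with $t>0$.
\end{proposition}

\begin{proof}
Let $(t,x)$ be regular with $t>0$, and write $p=p(t,x)$. Choose $p_s\in\Max(t+s\tau,x)$ and $p_s'\in\Max(t+s\tau,x+sv)$. Both converge to $p$ as $s\downarrow0$, by Lemma~\ref{l.support}. By \eqref{e.support}, the increment $f(t+s\tau,x)-f(t,x)$ lies between $s\tau\H(p)$ and $s\tau\H(p_s)$. Likewise, $f(t+s\tau,x+sv)-f(t+s\tau,x)$ lies between $s\la p_s,v\ra$ and $s\la p'_s,v\ra$. This proves \eqref{e.pointwise}. The other requirements follow from Lemma~\ref{l.support} and Corollary~\ref{c.mono}.
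\end{proof}

\begin{proposition}[Selection principle]\label{p.select}
A pointwise limit $u$ of approximate solutions $u_n$ is a monotone solution.
\end{proposition}

\begin{proof}
The functions $u_n$ are uniformly Lipschitz and convex along $k$, so $u$ has both properties. Fix $t>0$ and $x\in\C$. Let $r>0$ be a point of differentiability of $g(r')=u(t,x+r'k)$, and set $z=x+rk$.

\textit{Step 1 (convergence of gradients).} Let $(t_n,x_n,r_n)\to(t,x,r)$ with $x_n\in\C$. Set $z_n=x_n+r_nk$, and omit $t_n$ from the notation. For $v\in\cV$ and $\delta\in(0,r)$, Lemma~\ref{l.basic} gives
\begin{align*}
0\le\frac{u_n(z_n+\delta v)-u_n(z_n)}\delta-\la\nabla u_n(z_n),v\ra\le\la\nabla u_n(z_n+\delta k)-\nabla u_n(z_n),k\ra.
\end{align*}
By convexity along $k$, the upper limit of the right-hand side is at most
\begin{align*}
\delta^{-1}\big(g(r+2\delta)-g(r+\delta)-g(r)+g(r-\delta)\big),
\end{align*}
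which tends to zero with $\delta$. So, for any limit point $q$ of $\nabla u_n(t_n,z_n)$, the number $\la q,v\ra$ is the right derivative of $u(t,\cdot)$ at $z$ in the direction $v$. This determines $q=q(r)$, independently of the sequence. In particular, $q(r)=\lim_n\nabla u_n(t,x+rk)$ is increasing in $r$.

\textit{Step 2 (the equation).} Fix $\eta>0$. By Step 1, for all large $n$ and all $(t',x',r')$ in a fixed neighborhood of $(t,x,r)$, we have
\begin{align*}
\|\nabla u_n-q\|+|\H(\nabla u_n)-\H(q)|\le\eta\quad\text{at }(t',x'+r'k).
\end{align*}
Integrating along $v\in\cV$ and sending $n\to\infty$ gives, for small $s>0$,
\begin{align*}
|u(t+s\tau,z+sv)-u(t+s\tau,z)-s\la q,v\ra|\le\eta s.
\end{align*}
Next, take $x'$ near $x$ for which \eqref{e.approx} holds, and take $\eps>0$ small. Integrating $\partial_tu_n$ and sending $n\to\infty$ gives
\begin{align*}
\left|\frac1\eps\int_r^{r+\eps}\big(u(t+s\tau,x'+r'k)-u(t,x'+r'k)\big)\d r'-s\tau\H(q)\right|\le\eta s|\tau|.
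\end{align*}
We let $x'\to x$ and $\eps\to0$. Since $\eta$ is arbitrary, the last two displays prove \eqref{e.pointwise} at $(t,z)$ for $v\in\cV$. The case $v\in\C$ follows by scaling.
\end{proof}

\subsection{Viscosity solutions}\label{s.finite}

\begin{proof}[Proof of Theorem~\ref{t.finite}]
Fix $k\in\mathring\C$. The set $\cV=\C\cap(k-\C)$ is compact, has nonempty interior, and contains a neighborhood of $0$ in $\C$. Take $E=E'=\cH$, $\cK=\C$ and $\cK'=\cD$, with the norm on $E'$ prescribed by \ref{i.A2}. Then \ref{i.M} implies \ref{i.A1}--\ref{i.A3}.

\textit{Step 1 (monotone solutions are viscosity solutions).} Let $u$ be a monotone solution. Suppose that $u-\phi$ has a local maximum at $(t,z)\in(0,\infty)\times\mathring\C$. We can write $z=x+rk$ with $x\in\C$ and $r>0$. As in the proof of Proposition~\ref{p.cp}, $u$ is differentiable along $k$ at $(t,z)$, so it solves the equation there with some gradient $q$. Maximality gives
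\begin{align*}
\tau(\partial_t\phi-\H(q))+\la\nabla\phi-q,v\ra\ge0,\quad\forall\tau\in\R,\ v\in\C,
\end{align*}
with equality at the interior point $(\tau,v)=(0,k)$. Hence $\nabla\phi=q$ and $\partial_t\phi=\H(q)$, so $u$ is a subsolution.

At a local minimum of $u^\eps-\phi$, the same reasoning with \eqref{e.mollified} gives $\nabla\phi=\bar q$ and $\partial_t\phi=\bar h\ge\H(\bar q)$. So $u^\eps$ is a supersolution, and so is its uniform limit $u$.

\textit{Step 2 (uniqueness in $\mathfrak L$).} Set
\begin{align*}
\mathsf F(p)=\min_{q\in\cP}\max_{v\in\kappa\cV}\{\H(q)+\la p-q,v\ra\},\quad\forall p\in\cH.
\end{align*}
This function is Lipschitz and nondecreasing along $\C^*$. It equals $\H$ on $\cP$, because $\nabla\H(\cP)\subset\kappa\cV$. Every $u\in\mathfrak L$ satisfies $u(t,y)-u(t,x)\le\max_{p\in\cP}\la p,y-x\ra$. So a test function touching $u$ at an interior point has its spatial gradient in $\cP$. Hence viscosity solutions in $\mathfrak L$ also solve the equation with nonlinearity $\mathsf F$. For such a nonlinearity, \cite[Proposition~3.1]{CX} states that two Lipschitz viscosity solutions $u,w$ satisfy $\sup(u-w)=\sup_{\{0\}\times\C}(u-w)$. Uniqueness follows.

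\textit{Step 3 (conclusion).} The regular points form a Borel set, since the diameter of $\Max$ is upper semicontinuous. This set has full measure by Corollary~\ref{c.mono} and Fubini's theorem. Corollary~\ref{c.mono} and Proposition~\ref{p.exist} now give Part (2). Together with Steps 1 and 2, they also give Part (1).

For Part (3), let $u_n$ be the average of the translates $u(\cdot+\zeta/n)$, where $\zeta$ has a smooth density with compact support in $(0,\infty)\times\mathring\C$. Then $\nabla u_n(t,\cdot)$ is an increasing map into $\cP$, and $\partial_tu_n-\H(\nabla u_n)\to0$ locally in $L^1$. By Fubini's theorem, \eqref{e.approx} holds along a subsequence for almost every $x$. Proposition~\ref{p.select} and Step 1 then apply.

For Part (4), choose $\lambda$ such that $\nabla\H(\cP)+\lambda k\subset\C$. Apply Part (1) to $\H+\lambda\la\cdot,k\ra$ and $\psi(\cdot-nk)$. The resulting solution is $f(t,x+(\lambda t-n)k)$. Hence $f$ is a viscosity solution of the original equation on $\{(t,y):t>0,\ y\in\mathring\C+(\lambda t-n)k\}$, with a Lipschitz bound independent of $n$. These sets exhaust $(0,\infty)\times\cH$, and uniqueness on the whole space is classical.
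\end{proof}

\section{The cone of channels}\label{s.channels}

We now place the quantum model in the setting \ref{i.A1}--\ref{i.A3}. The order comes from data processing. Compactness is less evident, because the sizes of the matrices are unbounded.

\subsection{The order}
The pairing of channels is symmetric, and it is $1$-Lipschitz in each argument. It therefore extends to $\cQ_d\times\cQ_d$, and then bilinearly to the span of $\cQ_d$. We take $E=E'=\operatorname{span}\cQ$ with the supremum norm, and $\cV=\cP=\cQ$.

A channel $Q$ is a \textit{degradation} of $Q'$ if $Q_a=\Theta(Q'_a)$ for all $a$, for some completely positive trace-preserving map $\Theta$. Let $\cK=\cK'$ be the closed convex cone in $E$ generated by the corresponding differences $Q'-Q$.

We will use the following construction. Let $a,a'$ be possibly dependent labels, each with law $\pi$, and let $A$ be a finite-dimensional system whose state depends on $(a,a')$. For a channel $R$, let $\Gamma(R)$ send $a$ to the conditional state of the pair $(A,R_{a'})$. We call $\Gamma$ an \textit{insertion}.

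\begin{lemma}\label{l.order}\leavevmode
\begin{enumerate}
\item Assumptions \ref{i.A1} and \ref{i.A2} hold, except possibly for compactness.
\item\label{i.insert} For any insertion $\Gamma$, the map $R\mapsto\Gamma(R)-\Gamma(0)$ extends to a linear map on $E$ that has norm at most $2$ and preserves $\cK$.
\item The maps $\otimes$, $\Lambda$ and $\H$ extend to Lipschitz maps on $\cQ$. The function $\H$ has the increasing gradient $\nabla\H=d\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1). Let $Q,R$ be degradations of $Q',R'$. By Stinespring's theorem, the output of $R'$ is isometric to a pair consisting of the output of $R$ and another system $A$. Then $\la Q,R'-R\ra=I(Q;A|R)$, where we denote outputs by the names of their channels. Data processing gives $\la Q'-Q,R'-R\ra\ge0$. The pairing is separately continuous on $E$, so \ref{i.A1} follows. Every channel degrades to $0$ and is a degradation of $k$. The conditions on the norms hold by definition, with $L=1$.

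Part (2). Let $\Gamma'$ be the insertion obtained by exchanging $a$ and $a'$. Then
\begin{align*}
\la\Gamma(R)-\Gamma(0),R'\ra=I(R'_a;R_{a'}|A)=\la\Gamma'(R')-\Gamma'(0),R\ra.
\end{align*}
It follows that $\|\sum c_j(\Gamma(R_j)-\Gamma(0))\|\le2\|\sum c_jR_j\|$ for all real $c_j$. This gives the extension. It preserves $\cK$ because $\Gamma$ preserves degradation.

Part (3). Allow different channels $Q_l$ in the different slots of $\Lambda_j$. As a function of any one slot, each of $\otimes$ and $\Lambda_j$ is an insertion. So these maps extend to $\cQ$, and they are Lipschitz, affine and increasing in each slot. Since the labels are independent, the chain rule gives
\begin{align*}
I(W;Q_1,\dots,Q_d)=I\big(W;(Q_l)_{l\ne j}\big)+\big\la Q_j,\Lambda_j((Q_l)_{l\ne j})\big\ra.
\end{align*}
Thus $\H$ is the diagonal of a Lipschitz multi-affine function, and $\nabla\H=\sum_j\Lambda_j$.
\end{proof}

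\subsection{Ultraproducts}
We recall the facts on operator algebras that we need. Let $\omega$ be a free ultrafilter, and let $\sigma_n$ be invertible density matrices. Let $\mathcal I$ be the set of norm-bounded sequences of matrices $(y_n)$ with
\begin{align}\label{e.ideal}
\lim_\omega\tr\sigma_n(y_n^*y_n+y_ny_n^*)=0.
\end{align}
The \textit{Ocneanu ultraproduct} $\cM$ consists of the bounded sequences that multiply $\mathcal I$ into itself on both sides, taken modulo $\mathcal I$. We call a sequence of density matrices $\rho_n$ \textit{admissible} if $C^{-1}\sigma_n\le\rho_n\le C\sigma_n$ for all $n$. Such a sequence defines the same $\mathcal I$.

For faithful normal states $\rho,\rho'$ on a von Neumann algebra, we write $\theta^\rho$ for the modular group and $[\rho:\rho']_s$ for the Connes cocycle.
\begin{enumerate}[label={\rm(F\arabic*)}]
\item\label{i.F1} \cite[Section~3.1 and Theorem~4.1]{AH}. The algebra $\cM$ is a von Neumann algebra. An admissible sequence defines a faithful normal state $\rho=\lim_\omega\tr(\rho_n\,\cdot)$, and $\theta^\rho_s$ acts termwise by conjugation with $\rho_n^{\mathrm is}$. Applied to $2\times2$ block matrices, this shows that $[\rho:\rho']_s$ is represented by $\rho_n^{\mathrm is}(\rho_n')^{-\mathrm is}$.
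\item\label{i.F2} \cite[Chapter~VIII]{Takesaki}. The unitaries $u_s=[\rho:\rho']_s$ are strongly continuous in $s$, and they determine $\rho$ given $\rho'$. They satisfy
\begin{align*}
u_{s+s'}=u_s\theta_s^{\rho'}(u_{s'}),\qquad\theta^\rho_s=u_s\theta_s^{\rho'}(\cdot)u_s^*,\qquad[\rho:\rho'']_s=u_s[\rho':\rho'']_s.
\end{align*}
On a globally invariant subalgebra, $\theta^\rho$ is the modular group of the restricted state. If $z$ is positive, invertible and fixed by $\theta^\rho$, with $\rho(z^2)=1$, then $[\rho(z\cdot z):\rho]_s=z^{2\mathrm is}$.
\item\label{i.F3} \cite{Petz}, \cite[Sections~2 and~3]{JP}. If $D(\rho\|\rho')$ is finite and is unchanged by restriction to a subalgebra, then $[\rho:\rho']_s$ equals the cocycle of the restricted states. Also, let $\sigma$ be a convex combination of faithful normal states $\rho_a$. Then the algebra generated by all $[\rho_a:\sigma]_s$ is the range of a conditional expectation preserving every $\rho_a$, and restriction to it leaves these cocycles unchanged.
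\end{enumerate}

Let $\rho$ be a density matrix, and let $\rho'$ be a positive semi-definite matrix with $\rho\le c\rho'$. Denote their eigenpairs by $(\lambda_j,e_j)$ and $(\lambda_l',e_l')$. Let $\xi$ take the value $\log(\lambda_j/\lambda_l')$ with probability $\lambda_j|e_j^*e_l'|^2$. With the convention $\log0=0$ for matrices,
\begin{align}\label{e.xi}
\E\xi=\tr\rho(\log\rho-\log\rho'),\quad\E\xi^2=\tr\rho(\log\rho-\log\rho')^2,\quad\E e^{|\xi|}\le c+\tr\rho'.
\end{align}
The last bound follows from $\E e^{\xi}=\tr\rho^2(\rho')^{-1}\le c$ and $\E e^{-\xi}\le\tr\rho'$.

By Araki's definition of relative entropy \cite[Chapter~5]{OP}, the map $s\mapsto\rho([\rho:\rho']_s)$ is the characteristic function of a law with mean $D(\rho\|\rho')$. For matrices, this is the law of $\xi$. Hence \ref{i.F1} and the uniform integrability in \eqref{e.xi} give, for admissible sequences,
\begin{align}\label{e.Dlim}
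\lim_\omega D(\rho_n\|\rho_n')=D(\rho\|\rho').
\end{align}

\subsection{Compactness}
We describe channels by the moments of their cocycles, following the canonical states of Gu\c t\u a and Jen\v cov\'a \cite{GJ}.

Let $Q$ be a channel of arity $d$, restricted to the support of its average $\sigma=\sum_a\pi(a)Q_a$. The \textit{noisy version} of a label is obtained by resampling it from $\pi$ with probability $1/2$. Let $\tilde Q_a$ be the output state given that the noisy versions of the $d$ labels equal $a$. Then
\begin{align*}
2^{-d}\sigma\le\tilde Q_a\le(\min\nolimits_\cA\pi)^{-d}\sigma,\qquad\textstyle\sum_a\pi(a)\tilde Q_a=\sigma.
\end{align*}
The noise kernel is invertible, so each $Q_a$ is a fixed linear combination of the $\tilde Q_b$.

Let $\mathbb G_d$ be the free group on $\cA^d\times\mathbb Q$, and let $U$ be its unitary representation with $U(a,s)=\tilde Q_a^{\mathrm is}\sigma^{-\mathrm is}$. Set $\varphi_Q(w)=\tr\sigma U(w)$ for $w\in\mathbb G_d$. Direct sums of channels give convex combinations of these functions. Hence their closure $\Phi_d$ under pointwise convergence is convex, compact and metrizable.

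\begin{proposition}[Compactness]\label{p.compact}
The map $\varphi_Q\mapsto Q$ extends to a continuous affine surjection $\iota:\Phi_d\to\cQ_d$. In particular, $\cQ_d$ is compact.
\end{proposition}

\begin{proof}
It suffices to prove uniform continuity. Suppose that $\varphi_{Q^n}-\varphi_{Q'^n}\to0$ pointwise, and let $R^n$ be arbitrary channels of arity $d$. We must show that $\la Q^n,R^n\ra$ and $\la Q'^n,R^n\ra$ have the same limit along any $\omega$.

Let $\alpha_n=\sum_a\pi(a)Q^n_a\otimes R^n_a$, and let $\beta_n$ be the product of its marginals. Form the ultraproduct for $\beta_n$. For $\eps\in(0,1)$, the states $\alpha_n^\eps=(1-\eps)\alpha_n+\eps\beta_n$ are admissible. The standard bounds on the entropy of a mixture give
\begin{align*}
0\le(1-\eps)\la Q^n,R^n\ra-D(\alpha_n^\eps\|\beta_n)\le-\eps\log\eps-(1-\eps)\log(1-\eps).
\end{align*}
By \eqref{e.Dlim}, it is enough to show that $D(\alpha^\eps\|\beta)$ is the same for $Q^n$ and $Q'^n$.

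Let $\rho_{a,b}$ be the limit of the admissible states $\tilde Q^n_a\otimes\tilde R^n_b$, and let $\cN$ be generated by the cocycles $[\rho_{a,b}:\beta]_s$. Rational values of $s$ suffice to generate it. The joint moments of these cocycles under $\beta$ have the form $\lim_\omega\varphi_{Q^n}(w)\varphi_{R^n}(w')$, so they are the same for $Q'^n$. Since $\beta$ is faithful, the GNS construction gives an isomorphism between the two versions of $\cN$ that preserves $\beta$ and the cocycles. By \ref{i.F2} and \ref{i.F3}, it preserves the restriction of each $\rho_{a,b}$. It thus preserves the restriction of $\alpha^\eps$, which is a fixed linear combination of them.

Finally, the conditional expectation in \ref{i.F3} preserves $\alpha^\eps$ and $\beta$. So $D(\alpha^\eps\|\beta)$ can be computed on $\cN$, which completes the proof.
\end{proof}

\section{The limit of the conditional entropy}\label{s.limit}

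We introduce an enriched free energy and show that it gives approximate solutions. The main point is Proposition~\ref{p.decouple}, which replaces the concentration of overlaps. As in the classical pinning lemma \cite{Montanari,CKPZ}, the perturbation consists of revealing a few labels. We call an observation of type $k$ a \textit{pin}.

\subsection{The enriched free energy}
Let $B$ be a finite-dimensional system whose state depends on $X$. Its \textit{marginal channel} $Q_B$ sends $a$ to the state of $(i,B)$ given $X_i=a$, where $i$ is an independent uniform index. Let $O_R$ denote a new observation of type $R$. It is independent of $B$ given $X$, so
\begin{align}\label{e.add}
S(X|BO_R)-S(X|B)=I(O_R;B)-I(O_R;X).
\end{align}
If $R$ has arity one, the two terms on the right are $\la Q_B,R\ra$ and $\la k,R\ra$.

Given a finite sum $x=\sum_jr_jR_j$ of channels with $r_j\ge0$, let $B$ consist of $B_{N,t}$ and of independent Poisson numbers, with means $Nr_j$, of observations of the types $R_j$. We set
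\begin{align}\label{e.FN}
F_N(t,x)=\frac1N\E\,S(X|B)+t\,I(O_W;X)+\la k,x\ra.
\end{align}
Note that $I(O_W;X)=\H(k)+O(1/N)$.

\begin{lemma}\label{l.FN}
The function $F_N$ depends on the sum only through $x\in E$, and it extends to $\R_+\times\C$. Its derivatives are continuous, $\partial_tF_N$ is bounded uniformly in $N$, and $\nabla F_N(t,\cdot)$ is an increasing map into $\cQ$. For finite sums $x$,
\begin{align}\label{e.der}
\partial_tF_N=\E\,I(O_W;B),\qquad\nabla F_N=\E\,Q_B.
\end{align}
Moreover, $\psi=F_N(0,\cdot)$ does not depend on $N$. For $x=rR$ with $R\in\cQ$,
\begin{align}\label{e.psi}
\nabla\psi(x)=\sum_{n=0}^\infty e^{-r}\frac{r^n}{n!}R_0\otimes R^{\otimes n},\qquad\psi(x)=\la k-\nabla\psi(x),k\ra+\la k,x\ra.
\end{align}
\end{lemma}

\begin{proof}
Differentiate in the Poisson means and use \eqref{e.add}. This gives the formula for $\partial_tF_N$, which lies in $[0,d\log|\cA|]$. Now interpolate linearly between the coefficients of two finite sums $x$ and $x'$, and write $q=\E Q_B$. Along this path, the derivatives of $F_N$, $\partial_tF_N$ and $q$ are, respectively,
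\begin{align*}
\la q,x'-x\ra,\qquad N\E\la Q_{BO_W}-Q_B,x'-x\ra,\qquad N\E\,\Gamma_B(x'-x).
\end{align*}
Here $\Gamma_B$ is the linear extension of $R\mapsto Q_{BO_R}-Q_B$. It exists by Lemma~\ref{l.order}\,\eqref{i.insert}, since $R\mapsto Q_{BO_R}$ is an insertion.

So all three functions are Lipschitz in $x\in E$, and they are clearly Lipschitz in $t$. They are therefore well defined and extend by continuity. Lemma~\ref{l.order}\,\eqref{i.insert} also gives
\begin{align*}
\dist\big(q(x')-q(x),\cK\big)\le2N\dist(x'-x,\cK).
\end{align*}
This passes to the limit, so $q$ is increasing on $\C$.

At $t=0$, the labels are observed separately. Each is seen through $R_0$ and through a Poisson number, with mean $r$, of copies of $R$. This gives \eqref{e.psi} when $R$ is a channel, and the general case follows by continuity.
\end{proof}

\subsection{Concentration}
In this subsection and the next, $N$ tends to infinity along any sequence. The system $B=B_N$ consists of the side outputs and of a \textit{deterministic} number $O(N)$ of observations, with types from a fixed finite list. We denote its state by $\sigma_B$, and its state given $X$ by $\sigma_B(X)$.

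\begin{lemma}[Entropy under a bounded tilt]\label{l.tilt}
If $z$ is a positive operator on $B$ with $\tr\sigma_Bz^2=1$, then $|S(z\sigma_Bz)-S(\sigma_B)|\le C\|z\|\sqrt N$.
\end{lemma}

\begin{proof}
Let $Y=-\log\sigma_B$, whose mean under $\sigma_B$ is $S(\sigma_B)$.

\textit{Step 1 (two general bounds).} Any bipartite state satisfies $\rho_{AA'}\le(\dim A)\,1_A\otimes\rho_{A'}$. Hence \eqref{e.xi} gives
\begin{align}\label{e.local}
\tr\rho_{AA'}(\log\rho_{AA'}-\log\rho_{A'})^2\le C(1+\log\dim A)^2.
\end{align}
Next, let $\rho=\bigotimes_e\rho_e$ be a product state. Suppose that each $Y_e$ is self-adjoint and acts trivially on the factor $e$. Then
\begin{align}\label{e.ES}
\operatorname{Var}_\rho(Y)\le\sum_e\tr\rho(Y-Y_e)^2.
\end{align}
To see this, purify each $\rho_e$ by a vector $\zeta_e$. Let $P_e$ be the projection onto $\zeta_e$, and let $\zeta=\bigotimes_e\zeta_e$. The variance is $\|(1-\prod_eP_e)Y\zeta\|^2\le\sum_e\|(1-P_e)Y\zeta\|^2$, and $(1-P_e)Y_e\zeta=0$.

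\textit{Step 2 (variance).} The state $\sigma_B$ is block diagonal over the list $G$ of all recorded indices, and $G$ is uniformly distributed. Let $\sigma_G$ be the state of the outputs given $G$. On the support of that block, $Y=-\log\sigma_G+c$ for a constant $c$.

Given $X$, the state of $B$ is a product over the side outputs and the observations. For each such factor $e$, define $Y_e$ by replacing $\sigma_G$ with its marginal on the other outputs. This operator acts trivially on $e$, including its indices. By \eqref{e.local} in each block and \eqref{e.ES}, we get $\E\operatorname{Var}_{\sigma_B(X)}(Y)\le CN$.

For each label $i$, define $Y^{(i)}$ by replacing $\sigma_G$ with its marginal on the outputs that do not involve $i$. Then $\tr\sigma_B(X)Y^{(i)}$ does not depend on $X_i$. The number of outputs involving $i$ has a bounded second moment, so \eqref{e.local} gives $\tr\sigma_B(Y-Y^{(i)})^2\le C$. By the Efron--Stein inequality, the variance of $\tr\sigma_B(X)Y$ is at most $CN$. Adding the two contributions, we obtain $\operatorname{Var}_{\sigma_B}(Y)\le CN$.

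\textit{Step 3 (tilt).} The state $\rho=\sigma_B^{1/2}z^2\sigma_B^{1/2}$ has the same spectrum as $z\sigma_Bz$, and $\rho\le\|z\|^2\sigma_B$. Hence $0\le D(\rho\|\sigma_B)\le2\log\|z\|$, and Step 2 gives $|\tr\rho Y-S(\sigma_B)|\le C\|z\|\sqrt N$. We conclude from $S(\rho)=\tr\rho Y-D(\rho\|\sigma_B)$.
\end{proof}

\subsection{Decoupling}
Set $M=\lceil N^{2/3}\rceil$, and let $B^+$ be $B$ together with $M$ new pins.

\begin{proposition}[Decoupling]\label{p.decouple}
If $\|Q_{B^+}-Q_B\|\to0$, then $I(O_W;B)-\H(Q_B)\to0$.
\end{proposition}

\begin{proof}
The two terms are equal when $d=1$, so assume $d\ge2$. It suffices to prove convergence along an arbitrary free ultrafilter $\omega$. Set $Q=\lim_\omega Q_B$.

Let $\mathbf i=(i_1,\dots,i_d)$ be a uniform tuple of distinct indices. Let $Q_B^{(d)}$ be the channel of arity $d$ that sends $a$ to the state of $(\mathbf i,B)$ given $(X_{i_1},\dots,X_{i_d})=a$. Then
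\begin{align}\label{e.edge}
I(O_W;B)=\la Q_B^{(d)},W\ra+O(1/N).
\end{align}
We restrict $B$ to the support of $\sigma_B$. Let $\sigma_N$ be the state of $(\mathbf i,B)$, and let $(\cM,\sigma)$ be the corresponding ultraproduct.

\textit{Step 1 (cocycles of different labels commute).} For $J\subset\{1,\dots,d\}$ and $a\in\cA^J$, condition $(\mathbf i,B)$ on the noisy labels at $(i_l)_{l\in J}$ being $a$. These states are admissible; let $\rho^J_a$ be their limit. Set $u^j_b(s)=[\rho^{\{j\}}_b:\sigma]_s$.

Fix $j\notin J$. Consider the mutual information, given $(\mathbf i,B)$, between the noisy label at $i_j$ and those at $(i_l)_{l\in J}$. By data processing, it is at most $\la Q_{B^+}-Q_B,k\ra+O(1/N)$, which tends to zero. By \eqref{e.Dlim}, its limit is
\begin{align*}
\sum_{b\in\cA}\pi(b)\Big[D\Big(\bigoplus_{a\in\cA^J}\pi(a)\rho_{a,b}^{J\cup\{j\}}\,\Big\|\bigoplus_{a\in\cA^J}\pi(a)\rho_a^J\Big)-D\big(\rho_b^{\{j\}}\big\|\sigma\big)\Big].
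\end{align*}
Each bracket is the loss of relative entropy under restriction from $\bigoplus_a\cM$ to the diagonal copy of $\cM$. So each bracket is nonnegative, and therefore zero. By \ref{i.F3},
\begin{align}\label{e.markov}
\big[\rho_{a,b}^{J\cup\{j\}}:\rho_a^J\big]_s=u_b^j(s).
\end{align}

Take $J=\{l\}$, and write $u=u_b^j$ and $v=u^l_a$. By \eqref{e.markov}, $u$ is a cocycle for the modular groups of both $\sigma$ and $\rho_a^{\{l\}}$. Thus \ref{i.F2} gives
\begin{align*}
u(s)^*u(s+s')=\theta^\sigma_s(u(s'))=v(s)\,\theta^\sigma_s(u(s'))\,v(s)^*.
\end{align*}
So $v(s)$ commutes with $u(s)^*u(s+s')$ for all $s'$. The choice $s'=-s$ shows that it commutes with $u(s)$, and hence with every value of $u$.

Let $U^j$ be the representation of $\mathbb G_1$ generated by the $u_b^j(s)$. For $w\in\mathbb G_d$, let $w_j\in\mathbb G_1$ be its image under $(a,s)\mapsto(a_j,s)$. By \eqref{e.markov} and the chain rule, $[\rho_a^{\{1,\dots,d\}}:\sigma]_s=\prod_ju^j_{a_j}(s)$. Since the representations $U^j$ commute,
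\begin{align}\label{e.factor}
\lim_\omega\varphi_{Q_B^{(d)}}(w)=\sigma\big(U^1(w_1)\cdots U^d(w_d)\big).
\end{align}

\textit{Step 2 (a classical order parameter).} Let $U_{N,i}$ be the representation associated with the channel that sends $X_i$ to the state of $B$. Then $U^j(w)$ is represented by the block diagonal matrix with blocks $U_{N,i_j}(w)$. Set
\begin{align*}
Z_N(w)=\frac1N\sum_{i=1}^NU_{N,i}(w),\quad w\in\mathbb G_1.
\end{align*}
Call a sequence of operators $y_N$ on $B$ \textit{tame} if $y_N$ and $\sigma_B^{\pm1/2}y_N\sigma_B^{\mp1/2}$ are uniformly bounded. Tame sequences form a Banach $*$-algebra. They satisfy $y_N\sigma_By_N^*\le C\sigma_B$ and $y_N^*\sigma_By_N\le C\sigma_B$, so they define elements of $\cM$. If $c^{-1}\sigma_B\le\rho\le c\sigma_B$, then the unitary $\rho^{\mathrm is}\sigma_B^{-\mathrm is}$ satisfies these two inequalities with $C=c^2$. Hence $U_{N,i}(w)$ is tame uniformly in $i$, and $Z_N(w)$ is tame. Let $Z(w)\in\cM$ be the element it defines.

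The expression in \eqref{e.ideal} is convex in $y_n$. We can therefore average the relation $[U^2(w),U^1(w')]=0$ over $i_2$, and then over $i_1$. This shows that $Z(w)$ commutes with $U^1(w')$ and with $Z(w')$. Since $Z(w)^*=Z(w^{-1})$, these elements generate an abelian von Neumann algebra $\cZ$.

For rational $s$, the cocycle identity shows that $\theta^\sigma_s$ sends $Z(w)$ to some $Z(w')$. So $\cZ$ is globally invariant. As $\cZ$ is abelian, \ref{i.F2} implies that $\theta^\sigma$ fixes it pointwise. Since $\cZ$ commutes with $u_a^1$, it is also fixed by the modular group of $\rho_a^{\{1\}}$.

Let $\P$ be the joint spectral law of $(Z(w))_w$ under $\sigma$. It is a probability measure on the compact space of functions $\varphi$ from $\mathbb G_1$ to the closed unit disc. Averaging over distinct indices and over all indices differ by $O(1/N)$. Hence \eqref{e.factor} becomes
\begin{align}\label{e.mixture}
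\lim_\omega\varphi_{Q_B^{(d)}}=\int\varphi^{\boxtimes d}\,\d\P(\varphi),\qquad\text{where }\varphi^{\boxtimes d}(w)=\prod_{j=1}^d\varphi(w_j).
\end{align}
Similarly, $\lim_\omega\varphi_{Q_B}=\int\varphi\,\d\P$.

\textit{Step 3 (tilting).} Let $h$ be a real polynomial in finitely many coordinates $\varphi(w)$ and their conjugates, with $\int e^{2h}\d\P=1$. Represent $h(Z)$ by a self-adjoint polynomial $h_N$ in the $Z_N(w)$. Set $z_N=c_Ne^{h_N}$, where $c_N>0$ is chosen so that $\tr\sigma_Bz_N^2=1$. Both $z_N$ and $z_N^{-1}$ are tame, and $z_N$ represents $z=e^{h(Z)}$.

Define a channel $Q'_N$ by $(Q'_N)_a=z_N(Q_B)_az_N/\lambda_{N,a}$. The normalization is
\begin{align*}
\lambda_{N,a}=\E\Big[\frac{|\{i:X_i=a\}|}{N\pi(a)}\tr\sigma_B(X)z_N^2\Big]=1+O(N^{-1/2}).
\end{align*}
Adjoining the unused indices $i_2,\dots,i_d$ does not change $\varphi_{Q'_N}$. The noisy states of $Q_N'$ and their average are then admissible, with limits $\rho_a^{\{1\}}(z\cdot z)$ and $\sigma(z\cdot z)$. By \ref{i.F2} and Step 2, the cocycle between these limits is $z^{2\mathrm is}u_a^1(s)z^{-2\mathrm is}=u_a^1(s)$. Therefore,
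\begin{align}\label{e.tilted}
\lim_\omega\varphi_{Q'_N}(w)=\sigma(zU^1(w)z)=\sigma(zZ(w)z)=\int\varphi(w)e^{2h(\varphi)}\,\d\P(\varphi).
\end{align}

\textit{Step 4 (tilting adds no information).} We claim that, for each channel $R$,
\begin{align}\label{e.noinfo}
\la Q'_N,R\ra\le\la Q_B,R\ra+o(1).
\end{align}
Let $O_1,\dots,O_M$ be new observations of type $R$. Let $s_m$ be the entropy of $BO_1\cdots O_m$, and let $s_m'$ be the entropy of this state after conjugation by $z_N$. The conjugated states are marginals of one state that is exchangeable in the $O_m$. Strong subadditivity and Lemma~\ref{l.tilt} give
\begin{align*}
s_1'-s_0'\ge\frac{s_M'-s_0'}M=\frac{s_M-s_0}M+o(1).
\end{align*}
Each $BO_1\cdots O_m$ is a degradation of $B^+$, so
\begin{align*}
s_{m+1}-s_m=S(O_1)-\la Q_{BO_1\cdots O_m},R\ra\ge S(O_1)-\la Q_{B^+},R\ra.
\end{align*}
On the other hand, the conjugated state of $BO_1$ is $\sum_a\pi(a)\lambda_{N,a}(Q'_N)_a\otimes R_a$. In this state, the index of $O_1$ is uniform and independent of $B$. The output of $R$ has a fixed dimension, so the continuity of conditional entropy \cite{AF} lets us replace $\lambda_{N,a}$ by $1$ in the conditional entropy of that output. This gives
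\begin{align*}
s_1'-s_0'=S(O_1)-\la Q_N',R\ra+o(1).
\end{align*}
The last three displays and $\|Q_{B^+}-Q_B\|\to0$ prove \eqref{e.noinfo}.

\textit{Step 5 (conclusion).} By \eqref{e.tilted} and \eqref{e.noinfo}, the barycenter of $e^{2h}\P$ belongs to the closed set
\begin{align*}
\big\{\varphi\in\Phi_1:\ \la\iota(\varphi),R\ra\le\la Q,R\ra\ \text{ for all channels }R\big\}.
\end{align*}
By the Stone--Weierstrass theorem, the measures $e^{2h}\P$ approximate the Dirac mass at any point of the support of $\P$. So this support lies in the same set. Since $\iota$ is continuous and affine, $\int\iota(\varphi)\,\d\P=Q$. For each $R$, the continuous function $\la\iota(\varphi)-Q,R\ra$ is thus nonpositive on the support and has integral zero. Hence $\iota(\varphi)=Q$ on the support of $\P$.

For a channel $P$, we have $\varphi_P^{\boxtimes d}=\varphi_{P^{\boxtimes d}}$. By continuity, every $\varphi\in\Phi_1$ satisfies $\varphi^{\boxtimes d}\in\Phi_d$ and $\la\iota(\varphi^{\boxtimes d}),W\ra=\H(\iota(\varphi))$. Now \eqref{e.edge} and \eqref{e.mixture} give
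\begin{align*}
\lim_\omega I(O_W;B)=\int\H(\iota(\varphi))\,\d\P(\varphi)=\H(Q)=\lim_\omega\H(Q_B),
\end{align*}
as desired.
\end{proof}

\subsection{The approximate equation}

\begin{proposition}\label{p.approx}
The functions $F_N$ are approximate solutions.
\end{proposition}

\begin{proof}
By Lemma~\ref{l.FN}, only \eqref{e.approx} remains to be checked. Fix $t,T$, and take $x=r_1R$ with $r_1\geq 0$ and $R$ a channel. Such points are dense in $\C$.

At $(t,x+rk)$, the numbers $n=(n_W,n_R,n_k)$ of observations are Poisson with means $N(t,r_1,r)$. Write $B(n)$ for the system with these counts. Define $n^-$ by rounding each mean down, subtracting $M$, and taking the positive part. With probability tending to one, uniformly in $r\le T$, we have componentwise
\begin{align}\label{e.window}
n^-\le n\le n^-+2M.
\end{align}

An observation of arity $d$ is a degradation of $d$ pins. So, under \eqref{e.window}, $B(n)^+$ is a degradation of $B(n^-)$ together with $cM$ new pins, where $c=2d+5$. Set
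\begin{align*}
\gamma(l)=\la Q_{B(n_W^-,n_R^-,l)},k\ra,\qquad\Delta_N(r)=\gamma(n_k^-+cM)-\gamma(n_k^-).
\end{align*}
Under \eqref{e.window}, Lemma~\ref{l.basic}\,\eqref{i.norm} gives
\begin{align*}
\|Q_{B(n)^+}-Q_{B(n)}\|+\|Q_{B(n)}-Q_{B(n^-)}\|\le\Delta_N(r).
\end{align*}
The sequence $\gamma$ is nondecreasing with values in $[0,\log|\cA|]$. Hence $\int_0^T\Delta_N(r)\,\d r\le CM/N$, and $\Delta_N\to0$ in measure.

Consider any sequence $r_N\in[0,T]$ with $\Delta_N(r_N)\to0$. By Proposition~\ref{p.decouple} and the last display, we have
\begin{align*}
I(O_W;B(n))=\H(Q_{B(n^-)})+o(1),\qquad Q_{B(n)}=Q_{B(n^-)}+o(1),
\end{align*}
uniformly over $n$ satisfying \eqref{e.window}. By \eqref{e.der}, the error $\partial_tF_N-\H(\nabla F_N)$ at $(t,x+r_Nk)$ then tends to zero. The same holds along any subsequence of $N$. Therefore the error tends to zero in measure in $r\in[0,T]$. It is uniformly bounded, so integrating in $r$ and then in $t$ proves \eqref{e.approx}.
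\end{proof}

\end{document}
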